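\documentclass[11pt,a4paper]{article}
\usepackage[hmarginratio=1:1,bmargin=1.3in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumerate,titlesec,hyperref}
\titleformat{\section}[hang]{\centering\Large\bfseries}{\thesection.}{0.5cm}{}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}

\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fs}{\mathfrak s}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\A}{\mathbb A}
\newcommand{\Z}{\mathbb Z}
\newcommand{\gm}{\mathbb G_{\mathrm m}}
\newcommand{\tG}{\widetilde G}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
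\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Cay}{Cay}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Cores}{Cores}

\title{Serre's Conjecture II for trialitarian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $k$ be a field of dimension at most $2$. We establish the following results.
\begin{itemize}
\item Serre's Conjecture II holds for all groups of type $D_4$: if $G$ is a simply connected $k$-group of this type, trialitarian or not, then $H^1(k,G)=1$.
\item An adjoint $k$-group of type $D_4$ is determined by its cubic \'etale algebra and its Allen algebra.
\end{itemize}
The proof uses power operations on torsors, defined by means of the Kostant section, and the minimal nilpotent orbit of $E_8$. The same method shows that, over any field of characteristic $0$, an $E_8$-torsor split by a solvable extension of degree prime to $30$ is trivial.

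\medskip
\textbf{MSC Classes:} 11E72, 12G05, 12G10, 17B25, 20G10, 20G41.

\textbf{Keywords:} Galois cohomology, Serre's Conjecture II, triality, Kostant section, minimal nilpotent orbit.
\end{abstract}

\section{Introduction}

This article is about torsors under trialitarian groups, the forms of $\mathrm{Spin}_8$ whose three $8$-dimensional representations are permuted transitively by the Galois group. Among the groups with a Dynkin diagram of type $A$, $B$, $C$ or $D$, they are the only ones for which Serre's Conjecture II has remained open. We prove the conjecture for them.

\paragraph{Serre's Conjecture II.} The \emph{dimension} of a field is understood in the sense of Kato, see \cite[Def.~2.1]{GILA}. In characteristic $0$ it is the cohomological dimension of the absolute Galois group. The following conjecture dates from 1962, see \cite{Se95}.

\begin{conj}[Serre]
If $k$ is a field of dimension $\leq 2$ and $G$ is a semisimple simply connected $k$-group, then $H^1(k,G)=1$.
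\end{conj}

The case of inner type $A$ is due to Merkurjev and Suslin. Bayer-Fluckiger and Parimala \cite{BP} treated the remaining classical groups and the types $G_2$ and $F_4$ over perfect fields; see \cite{BFT,ILA} for imperfect fields. Trialitarian groups are excluded from these results.

To a trialitarian group one attaches a cubic extension $L/k$ and a central simple $L$-algebra $A$ of degree $8$ and period at most $2$, its \emph{Allen algebra}. The conjecture was proved when $A$ is split \cite{KMRT,Ga01}, and more generally when $A$ has index at most $2$ by Gille \cite{Gi01} and Chernousov \cite{Ch03}. This is enough for fields over which period equals index, and it is how type $D_4$ is handled over geometric fields of dimension $2$ in \cite{CTGP,dJHS} and over complete discretely valued fields by Gille, Izquierdo and Lucchini Arteche in \cite{GILA}. However, a field of dimension $2$ may carry algebras of period $2$ and arbitrarily large index \cite{Me91}. Our main theorem makes no assumption on $A$.

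\begin{theorem}[Theorem \ref{thm main}]\label{thm main intro}
Let $k$ be a field of dimension $\leq 2$ and let $G$ be a simply connected $k$-group of type $D_4$. Then $H^1(k,G)=1$.
\end{theorem}

The conjecture therefore holds for every group with no factor of type $E_6$, $E_7$ or $E_8$ (Corollary \ref{cor ABCD}); we do not settle these three types. It also follows that, over such a field, groups of type $D_4$ are determined by the pair $(L,A)$ (Corollary \ref{cor classification}).

\paragraph{Adams operations.} Assume that $k$ has characteristic $0$ and let $G_0$ be a quasi-split adjoint $k$-group. By Steinberg's proof of Conjecture I \cite{St65}, every $G_0$-torsor reduces to a maximal torus. If the reduction is made with the Kostant section, then multiplying the toral class by $n$ gives a well-defined map
\[\psi^n:H^1(k,G_0)\to H^1(k,G_0).\]
Theorem \ref{thm main intro} comes from two properties of $\psi^3$ in type $D_4$.

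\begin{theorem}[Theorems \ref{thm descent} and \ref{thm psi3}]\label{thm psi intro}
Let $G_0$ be of type $D_4$ and let $\xi,\xi'\in H^1(k,G_0)$.
\begin{enumerate}[(i)]
\item If $\xi$ and $\xi'$ differ by a torsor under the simply connected group that has an $L$-point, then $\psi^3\xi=\psi^3\xi'$.
\item If $k$ has dimension $\leq 2$, then $\psi^3\xi=\xi$.
\end{enumerate}
\end{theorem}

Statement (i) plays the role of a restriction--corestriction argument. Over a field of dimension $\leq 2$ the required $L$-point always exists, because the group becomes classical over $L$. To prove (ii) we embed two copies of the twisted Lie algebra in a Lie algebra of type $E_8$. The minimal nilpotent orbit then carries a family of torsors that joins $\xi$ to $\psi^3\xi$ and is defined outside a subset of codimension $2$. Such a family has isomorphic fibres at all rational points.

Several ingredients come from earlier work. The centralizer of the Kostant section is used as in Ng\^o's work \cite{Ng10}. The use of torsors over the affine line and of Bruhat--Tits theory in the study of Conjecture II goes back to Gille \cite{Gi01}. The proof of (i) uses a dihedral variant of the norm map for twisted conjugacy classes \cite{Kot82}. The decomposition of $E_8$ under $D_4\times D_4$ is the triality model, see \cite{LM02}, and Lemma \ref{lem moment} (i) is the counterpart for orbits of the correspondence of infinitesimal characters for this dual pair, cf.~\cite{Li99,Lo03}. We name the maps $\psi^n$ after the unstable Adams operations of homotopy theory \cite{Su74}. Over local and global fields, power operations on Galois cohomology have been constructed by other means in \cite{BRG}.

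\paragraph{Torsors of type $E_8$.} Serre has asked whether a torsor with a zero-cycle of degree $1$ is trivial \cite[\S 2.4]{Se95}. For $E_8$, a positive answer would imply that a torsor split by an extension of degree prime to $30$ is trivial. The argument behind Theorem \ref{thm psi intro} (i) proves this for solvable extensions.

\begin{theorem}[Theorem \ref{thm E8}]\label{thm E8 intro}
Over a field of characteristic $0$, a torsor under the split group of type $E_8$ is trivial as soon as it is split by a solvable Galois extension of degree prime to $30$.
\end{theorem}

\subsection*{Outline of the article}
We collect the results we need from the literature in \S\ref{sec prel} and define the maps $\psi^n$ in \S\ref{sec Adams}. The two parts of Theorem \ref{thm psi intro} are proved in \S\ref{sec descent} and \S\ref{sec orbit}, which are independent of each other. Theorem \ref{thm main intro} and its corollaries are deduced in \S\ref{sec Serre}, and Theorem \ref{thm E8 intro} is proved in \S\ref{sec E8}.

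\section{Notations and Preliminaries}\label{sec prel}

We keep the following conventions.
\begin{itemize}
\item Except in \S\ref{sec Serre}, the field $k$ has characteristic $0$.
\item For a field $F$ of characteristic $0$, we write $\bar F$ for an algebraic closure and $\Gamma_F$ for $\mathrm{Gal}(\bar F/F)$.
\item $G_0$ is a quasi-split adjoint $k$-group with Lie algebra $\g_0$. Torsors are right torsors. For a $G_0$-torsor $\cE$, we write $G_\cE=\Aut(\cE)$ for the twisted group and $\g_\cE$ for its Lie algebra. A point $p$ of $\cE$ defines an isomorphism $p:\g_0\to\g_\cE$.
\end{itemize}
We use freely that the $k$-points of a connected linear $k$-group are Zariski dense.

\subsection{Groups of type $D_4$}\label{sec D4}

Let $G$ be an adjoint $k$-group of type $D_4$, let $\tG$ be its simply connected cover and let $Z$ be the centre of $\tG$. The set $I$ of the three ends of the Dynkin diagram is a $\Gamma_k$-set, and it corresponds to a cubic \'etale $k$-algebra $L$. The group is \emph{trialitarian} if $L$ is a field. Each $i\in I$ gives an $8$-dimensional orthogonal representation $V_i$ of $\tG_{\bar k}$, whose set of weights we denote by $\Omega_i$. In the usual coordinates the roots are the $\pm\varepsilon_a\pm\varepsilon_b$. The three sets $\Omega_i$ consist respectively of the $\pm\varepsilon_a$, and of the vectors $\frac12(\pm1,\pm1,\pm1,\pm1)$ with an even, respectively odd, number of minus signs.

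The Tits algebras of the $V_i$ form an Azumaya $L$-algebra $A$ of degree $8$, the Allen algebra. The group $Z$ is the kernel of the norm $R_{L/k}\mu_2\to\mu_2$, and it is a direct factor of $R_{L/k}\mu_2$ because $3$ is odd. So the map $H^2(k,Z)\to\Br(L)$ is injective. It sends the Tits class of $G$ to $[A]$, see \cite[\S\S 31, 44]{KMRT}. The exact sequence $H^1(k,\tG)\to H^1(k,G)\to H^2(k,Z)$ thus gives the following statement.

\begin{lemma}\label{lem Tits class}
An adjoint $k$-group of type $D_4$ whose pair $(L,A)$ is isomorphic to that of $G$ is the twist of $G$ by a $\tG$-torsor.
\end{lemma}

The assumption on the dimension of $k$ will enter only through the following known results.

\begin{theorem}\label{thm known}
Assume that $k$ has dimension $\leq 2$.
\begin{enumerate}[(a)]
\item If $L$ is not a field, then $H^1(k,\tG)=1$ \cite{BP}.
\item If $L$ is a field and $A$ has index $\leq 2$, then $H^1(k,\tG)=1$ \cite{Gi01,Ch03}, \cite[Thm.~8.1.5]{Gi19}.
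\item In all cases, the map $H^1(k,Z)\to H^1(k,\tG)$ is trivial \cite[Thm.~6]{Gi01}.
\end{enumerate}
\end{theorem}

\subsection{Torsors over affine spaces}

For a field extension $F/k$, a class in $H^1(F(\!(\pi)\!),G_0)$ is called \emph{unramified} if it comes from $H^1(F[\![\pi]\!],G_0)$.

\begin{lemma}\label{lem constant}
Let $U$ be a dense open subset of $\A^n_k$ and let $\cE$ be a $G_0$-torsor over $U$. In each of the following cases, the fibres of $\cE$ at the points of $U(k)$ are all isomorphic.
\begin{enumerate}[(i)]
\item The complement of $U$ has codimension $\geq 2$.
\item We have $n=1$, and $\cE$ is unramified over the completion of $k(t)$ at every closed point of $\A^1_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the theorem of Raghunathan and Ramanathan \cite{RR}, every $G_0$-torsor over $\A^1_k$ comes from $k$. In case (ii), $\cE$ extends to $\A^1_k$ by patching. In case (i), the lines through a given point of $U$ that meet the complement of $U$ lie in a hypersurface. Hence any two points of $U(k)$ can be joined to a general third one by lines contained in $U$.
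\end{proof}

\subsection{The Kostant section}\label{sec Kostant}

We refer to \cite{Ko63} and \cite[\S\S 1.2, 2.1]{Ng10}. Let $\chi:\g_0\to\fc:=\g_0/\!/G_0$ be the adjoint quotient. An element of $\g_0$ is \emph{regular} if the dimension of its centralizer is the rank. The regular elements form an open subset $\g_0^\reg$ whose complement has codimension $3$. A Galois-stable pinning gives a principal $\mathfrak{sl}_2$-triple $(e,h,f)$ over $k$, and $\chi$ maps the affine space $f+\ker(\ad e)$ isomorphically onto $\fc$. The inverse map is the Kostant section $\kappa:\fc\to\g_0^\reg$. The morphism
\begin{equation}\label{eq Kostant}
G_0\times\fc\to\g_0^\reg,\qquad (g,c)\mapsto\Ad(g)\kappa(c),
\end{equation}
is smooth and surjective. The centralizer $J\subset G_0\times\fc$ of $\kappa$ is a smooth commutative group scheme over $\fc$. For a $k$-scheme $S$ and $c\in\fc(S)$ we denote its pull-back by $J_c$. If $\kappa(c)$ is semisimple, then $J_c$ is a maximal torus.

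\subsection{Buildings}\label{sec buildings}

Assume that $G_0$ has type $D_4$. Let $F/k$ be a field extension, put $K=F(\!(\pi)\!)$ and let $\eta\in H^1(K,G_0)$. By Steinberg's theorem, $\eta$ is trivial over the maximal unramified extension $K^{\mathrm{unr}}$. It is thus given by a cocycle $\Gamma_F\to G_0(K^{\mathrm{unr}})$, which defines a twisted action of $\Gamma_F$ on the building of $G_0$ over $K^{\mathrm{unr}}$. The types of the vertices are the nodes of the affine diagram, which consists of a central node $*$ and four ends. The induced action on the ends is a homomorphism $\Gamma_F\to S_4$ whose composite with $S_4\to S_3$ is the action on $I$. For a facet $C$, let $D(C)$ be the set of nodes that are not the type of a vertex of $C$. We use the following facts \cite[\S 5]{BT2}, \cite{BT3}, \cite[\S\S 2, 3]{Ti79}.
\begin{enumerate}[(B1)]
\item The class $\eta$ is unramified if and only if $\Gamma_F$ fixes a vertex whose type is an end. Indeed, $G_0$ being adjoint, these vertices form a single orbit under $G_0(K^{\mathrm{unr}})$, and the stabilizer of the standard one is the group of integral points.
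\item Let $C$ be a $\Gamma_F$-stable facet. The reductive quotient $M_C$ of its parahoric group scheme is an $F$-group of absolute rank $4$, whose Dynkin diagram with Galois action is $D(C)$. The stable facets having $C$ as a face correspond to the parabolic $F$-subgroups of $M_C$. So $C$ is a maximal stable facet if and only if the derived group of $M_C$ is anisotropic.
\item All maximal $\Gamma_F$-stable facets have the same type.
\item The connected centre of $M_C$ is split if $\Gamma_F$ fixes the vertices of $C$. A maximal torus of $M_C$ split by a finite extension $F'/F$ lifts to a maximal torus, split by $F'(\!(\pi)\!)$, of the twist of $G_0$ by $\eta$.
\end{enumerate}
Replacing $F$ by a finite extension amounts to restricting the action to an open subgroup of $\Gamma_F$.

\section{Adams operations on torsors}\label{sec Adams}

Let $\cE$ be a $G_0$-torsor over a $k$-scheme $S$. The map $\chi$ induces a map $\g_\cE\to\fc$, denoted by the same letter. Let $x\in\g_\cE(S)$ be everywhere regular and put $c=\chi(x)$. Since \eqref{eq Kostant} is smooth and surjective, the scheme
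\[\{p\in\cE : p(\kappa(c))=x\}\]
is a torsor under $J_c$. We denote its class in the abelian group $H^1(S,J_c)$ by $a(x)$. It depends only on the isomorphism class of the pair $(\cE,x)$, and it is compatible with base change.

For $\alpha\in H^1(S,J_c)$, let $[\alpha]$ be its image in $H^1(S,G_0)$. Then $[a(x)]$ is the class of $\cE$. Conversely, every $\alpha$ is of the form $a(x)$: take for $\cE$ the induced $G_0$-torsor and for $x$ the section defined by the $J_c$-invariant element $\kappa(c)$.

\begin{proposition}\label{prop Adams}
Let $n\in\Z$ and let $F/k$ be a field extension. There is a unique map $\psi^n:H^1(F,G_0)\to H^1(F,G_0)$ such that
\[\psi^n[\alpha]=[n\alpha]\qquad\text{for all } c\in\fc(F)\text{ and }\alpha\in H^1(F,J_c).\]
It is compatible with extensions of $F$.
\end{proposition}

\begin{proof}
Let $\cE$ be a $G_0$-torsor over $F$. We must show that $[n\,a(x)]$ does not depend on $x\in\g_\cE^\reg(F)$. These classes are the fibres of the $G_0$-torsor $[n\,a(x_{\mathrm{univ}})]$ over $\g_\cE^\reg$, where $x_{\mathrm{univ}}$ is the tautological section. So Lemma \ref{lem constant} (i) applies.
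\end{proof}

\begin{lemma}\label{lem D4 tori}
Assume that $G_0$ has type $D_4$. Let $\cE$ be a $G_0$-torsor over a field $F\supset k$, let $x\in\g_\cE(F)$ be regular semisimple and put $c=\chi(x)$.
\begin{enumerate}[(i)]
\item We have $\chi(-x)=c$ and $a(-x)=-a(x)$.
\item If $L\otimes_kF$ is not a field, then $H^1(F,J_c)$ is killed by $4$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\theta=\rho^\vee(-1)\in G_0(k)$, where $\rho^\vee$ is half the sum of the positive coroots. The element $f$ has height $-1$, and $\ker(\ad e)$ is spanned by elements of heights $1,3,3,5$. Hence $\Ad(\theta)\kappa(c)=-\kappa(c)$. So $\theta$ normalizes the maximal torus $J_c$. Since $\kappa(c)$ is regular and $-1$ belongs to the Weyl group, $\theta$ acts on $J_c$ by inversion. The map $p\mapsto p\theta$ therefore identifies the torsor $a(-x)$ with the opposite of $a(x)$.

(ii) One of the sets $\Omega_i$ attached to the torus $J_c$ is $\Gamma_F$-stable. Identify weights with coweights by the standard scalar product. The cocharacter lattice $\Lambda$ of $J_c$ is then the weight lattice, and $2\omega$ lies in the root lattice for $\omega\in\Omega_i$. Consider the equivariant maps
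\[\Lambda\to\Z[\Omega_i],\quad \lambda\mapsto\sum_{\omega\in\Omega_i}\langle 2\omega,\lambda\rangle[\omega],\qquad\text{and}\qquad \Z[\Omega_i]\to\Lambda,\quad[\omega]\mapsto\omega.\]
Their composite is multiplication by $4$. So multiplication by $4$ on $J_c$ factors through a quasi-trivial torus, and we conclude by Hilbert's Theorem 90.
\end{proof}

\section{Descent along the cubic extension}\label{sec descent}

In this section $G_0$ has type $D_4$, and the dimension of $k$ is arbitrary. Let $\cE$ be a $G_0$-torsor over $k$, and put $G=G_\cE$ and $\g=\g_\cE$. A $\tG$-torsor $X$ gives a second $G_0$-torsor $\cE'=X\times^{\tG}\cE$. We write $\xi$ and $\xi'$ for the classes of $\cE$ and $\cE'$.

\begin{theorem}\label{thm descent}
If $X(L)\neq\emptyset$, then $\psi^3\xi=\psi^3\xi'$.
\end{theorem}

We shall join these two classes by a torsor over an open subset of the affine line. The following criterion will show that it extends to the whole line.

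\begin{proposition}\label{prop local}
Let $F/k$ be a field extension, put $K=F(\!(\pi)\!)$ and let $\eta\in H^1(K,G_0)$. Assume that
\begin{enumerate}[(i)]
\item $\eta$ becomes unramified over each factor of $L\otimes_kK$;
\item $\psi^4\eta=1$.
\end{enumerate}
Then $\eta$ is unramified.
\end{proposition}

\begin{proof}
If $F':=L\otimes_kF$ is not a field, it has a factor equal to $F$ and there is nothing to prove. Assume that it is a field, and use the notation of \S\ref{sec buildings}. By (i) and (B1), the subgroup $\Gamma_{F'}$ fixes one of the four ends. Since it has index $3$, the group $\Gamma_F$ is not transitive on the ends. But $\Gamma_F$ is transitive on $I$. Hence it fixes one end, which we call $0$, and the other three form a $\Gamma_F$-set that we identify with $I$.

Let $C$ be a maximal $\Gamma_F$-stable facet. If $0\notin D(C)$, then the vertex of $C$ of type $0$ is fixed, and $\eta$ is unramified by (B1). Otherwise $D(C)$ is one of $\{0\}$, $\{0\}\cup I$ and $\{0,*\}$. We exclude these in turn.

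\emph{Case 1: $D(C)=\{0\}$.} Let $C'$ be the face of $C$ with $D(C')=\{0,*\}$. The derived group of $M_{C'}$ is of inner type $A_2$ and has a proper parabolic subgroup, so it is split. A Borel subgroup then gives a stable facet larger than $C$, a contradiction.

\emph{Case 2: $D(C)=\{0\}\cup I$.} The derived group of $M_C$ is isogenous to
\[\mathrm{SL}_1(Q_0)\times R_{F'/F}\mathrm{SL}_1(Q_1),\]
where $Q_0$ and $Q_1$ are quaternion division algebras over $F$ and $F'$. Extend scalars to $F'$. An end fixed by $\Gamma_{F'}$ corresponds to a factor $\mathrm{SL}_1(Q)$, where $Q$ is either $Q_0\otimes_FF'$ or the conjugate of $Q_1$ by an $F$-automorphism of $F'$. In both cases $Q$ is a division algebra. By (B2) and (B3), no such end is the type of a vertex of a maximal $\Gamma_{F'}$-stable facet. This contradicts (i) and (B1).

\emph{Case 3: $D(C)=\{0,*\}$.} The derived group of $M_C$ is isogenous to $\mathrm{SL}_1(B)$, where $B$ is a division $F$-algebra of degree $3$. Both this property and our hypotheses survive a quadratic extension of $F$, so we may assume that $F'/F$ is cyclic. Then $\Gamma_{F'}$ acts trivially on the affine diagram. Choose $i\in I$ and let $C'$ be the face of $C$ with $D(C')=\{0,*,i\}$. Over $F'$, the derived group of $M_{C'}$ is of inner type $A_3$ and has a parabolic subgroup with Levi factor of type $A_2$. It is therefore split, so that $F'$ splits $B$.

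Thus $F'$ is a maximal subfield of $B$, and by (B4) the twist of $G_0$ by $\eta$ has a maximal torus $T$ split by $F'(\!(\pi)\!)$. Take a regular element $x$ in the Lie algebra of $T$. Then $J_{\chi(x)}\cong T$, so $3a(x)=0$ and
\[\eta=[a(x)]=[4a(x)]=\psi^4\eta=1.\]
By (B1) and (B3), the type of some vertex of $C$ is fixed by $\Gamma_F$. This is absurd, since the set of these types is $I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm descent}]
We may assume that $L$ is a field, since otherwise $X$ is trivial. The letters $i,j,l$ will denote the three elements of $I=\mathrm{Hom}_k(L,\bar k)$ in some order. A family of objects over $\bar k$ indexed by such letters is called \emph{equivariant} if each $\tau\in\Gamma_k$ carries the member with indices $i,j,\dots$ to the member with indices $\tau i,\tau j,\dots$.

\emph{Step 1: deforming the cocycle.} The representation $V_l$ identifies $\g_{\bar k}$ with $\mathfrak{so}(V_l)$. On the open set where $1-y$ is invertible on $V_l$, the Cayley map $y\mapsto(1+y)(1-y)^{-1}$ is an open immersion into $\mathrm{SO}(V_l)$. Let $\Cay_l$ be its composite with $\mathrm{SO}(V_l)\to G_{\bar k}$. The maps $\Cay_l$ are \'etale, they form an equivariant family, and $\Cay_l(-y)=\Cay_l(y)^{-1}$.

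A point of $X(L)$ is an equivariant family $(p_i)$ in $X(\bar k)$. Since $X(L)$ is nonempty, it is Zariski dense in $R_{L/k}(X_L)$. So we can choose $(p_i)$ such that, for all $i,j,l$, the image of $p_i^{-1}p_j\in\tG(\bar k)$ in $\mathrm{SO}(V_l)$ is the Cayley transform of an element $y_{ij}\in\g_{\bar k}$. This element is unique. Hence the family $(y_{ij})$ is equivariant and satisfies $y_{ji}=-y_{ij}$. Let $(v_{ij})$ be another equivariant family in $\g_{\bar k}$ with $v_{ji}=-v_{ij}$, to be chosen below, and set
\[g_{ij}(t)=\Cay_l\bigl(t\,y_{ij}+t(1-t)\,v_{ij}\bigr)\in G(\bar k(t)).\]
These elements are defined at $t=0$ and $t=1$. We have $g_{ji}=g_{ij}^{-1}$ and $g_{ij}(0)=1$, and $g_{ij}(1)$ is the image of $p_i^{-1}p_j$. In particular the product $g_{ij}g_{jl}g_{li}$ takes the value $1$ at $t=0$ and at $t=1$.

\emph{Step 2: an element over $L$ whose invariants are defined over $k$.} Using the Killing form, define a morphism $\varphi:G\to\g$ by
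\[(\varphi(g),y)=\mathrm{Tr}(\Ad(g)\circ\ad(y))\qquad\text{for all }y\in\g.\]
It commutes with conjugation and satisfies $\varphi(g^{-1})=-\varphi(g)$. It vanishes at $1$, where its differential is the identity. Let $(\vartheta_i)$ be the conjugates of a primitive element of $L$, and put $\Delta_{ijl}=(\vartheta_i-\vartheta_j)(\vartheta_j-\vartheta_l)(\vartheta_l-\vartheta_i)$. Define
\[x_i(t)=\frac{\Delta_{ijl}}{t(1-t)}\,\varphi\bigl(g_{ij}(t)g_{jl}(t)g_{li}(t)\bigr).\]
Exchanging $j$ and $l$ inverts the product and changes the sign of $\Delta_{ijl}$, so $x_i$ depends only on $i$. The family $(x_i)$ is equivariant and therefore defines an element $x\in\g\otimes_kL(t)$. Since $\Delta_{ijl}=\Delta_{jli}$, we have
\begin{equation}\label{eq conjugate}
x_i=\Ad(g_{ij})\,x_j.
\end{equation}

By Step 1, $x_i$ has no pole at $0$ or $1$. Its values there are nonzero multiples of the derivatives of $g_{ij}g_{jl}g_{li}$. The argument of $\Cay_l$ has derivative $y_{ij}+v_{ij}$ at $0$ and $y_{ij}-v_{ij}$ at $1$, and $\Cay_l$ is \'etale. So $x_i(0)$ and $x_i(1)$ are surjective affine functions on the $\bar k$-vector space of all antisymmetric families $(v_{ij})$. The equivariant families form a $k$-structure of this space. We can thus choose $(v_{ij})$ so that $x_i(0)$ and $x_i(1)$ are regular semisimple.

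Let $U\subset\A^1_k$ be an open neighbourhood of $\{0,1\}$ over which the $g_{ij}$ are defined and the $x_i$ are defined and regular semisimple. By \eqref{eq conjugate}, $c:=\chi(x_i)$ is independent of $i$, so it belongs to $\fc(U)$. We set
\[\alpha=a(x)\in H^1(U_L,J_c),\qquad \beta=\Cores_{L/k}(\alpha)\in H^1(U,J_c),\qquad \eta=[\beta]\in H^1(U,G_0).\]

\emph{Step 3: the fibres of $\eta$ at $0$ and $1$.} By \eqref{eq conjugate}, $x_i(0)$ is independent of $i$, so it is an element $x^0\in\g(k)$. Thus $\alpha(0)=\Res_{L/k}a(x^0)$ and $\eta(0)=[3a(x^0)]=\psi^3\xi$.

Each $p_i$ defines an isomorphism $\cE_{\bar k}\to\cE'_{\bar k}$, hence an isomorphism of Lie algebras. By \eqref{eq conjugate} at $t=1$, the element $p_i(x_i(1))$ is independent of $i$, so it is an element $x^1\in\g_{\cE'}(k)$. The pairs $(\cE_L,x(1))$ and $(\cE'_L,x^1)$ are isomorphic. Thus $\alpha(1)=\Res_{L/k}a(x^1)$ and $\eta(1)=\psi^3\xi'$.

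\emph{Step 4: $\eta$ is unramified.} Together with $g_{ii}:=1$, the $g_{ij}$ define an element of $G(U_{L\otimes_kL})$. By \eqref{eq conjugate} it conjugates the two pull-backs of $x$, so the two pull-backs of $\alpha$ to $U_{L\otimes_kL}$ are equal. As corestriction commutes with base change, we get $\Res_{L/k}\beta=3\alpha$. Hence
\[\eta_{L(t)}=[3\alpha]_{L(t)}=(\psi^3\xi)_{L(t)},\]
which is a constant class. Moreover $4\alpha$ vanishes over $L(t)$ by Lemma \ref{lem D4 tori} (ii), so
\[\psi^4(\eta_{k(t)})=[4\beta]_{k(t)}=1.\]
By Proposition \ref{prop local}, $\eta$ is unramified over the completion of $k(t)$ at every closed point of $\A^1_k$. Lemma \ref{lem constant} (ii) gives $\eta(0)=\eta(1)$.
\end{proof}

\section{The minimal orbit of $E_8$}\label{sec orbit}

We still assume that $G_0$ has type $D_4$. We fix a $G_0$-torsor $\cE$ over $k$ with class $\xi$, and we put $G=G_\cE$ and $\g=\g_\cE$.

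\begin{theorem}\label{thm psi3}
If $k$ has dimension $\leq 2$, then $\psi^3\xi=\xi$.
\end{theorem}

Let $R$ be the root system of type $D_4$. In the coordinates of \S\ref{sec D4}, the usual model of the root system of type $E_8$ is
\begin{equation}\label{eq E8 roots}
\Phi=(R\times 0)\cup(0\times R)\cup\bigcup_{i\in I}(\Omega_i\times\Omega_i).
\end{equation}
In an absolutely simple, simply laced Lie algebra $\h$, we call \emph{root elements} the elements that are geometrically conjugate to a root vector. They form the minimal nilpotent orbit, which is stable under $\gm$ and has dimension $10$ in type $D_4$ and $58$ in type $E_8$. They are characterized among nonzero elements $e$ by the condition that $[e,[e,\h]]$ lies in the line spanned by $e$.

\begin{lemma}\label{lem E8}
There exist a $k$-group $H$ of type $E_8$, with Lie algebra $\h$, and an embedding $\g\oplus\g\subset\h$ with the following properties.
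\begin{enumerate}[(i)]
\item Over $\bar k$ we have $\h=\g\oplus\g\oplus\bigoplus_{i\in I}V_i\otimes V_i$ as a module over $\g\oplus\g$.
\item The centralizer $\fs$ of the diagonal copy of $\g$ is $k$-isomorphic to $\mathfrak{sl}_2$, and its nonzero nilpotent elements are root elements of $\h$.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $\Gamma_k$ acts on $R$ through the diagram automorphisms defined by $G_0$. The diagonal action preserves \eqref{eq E8 roots} and gives a homomorphism $\Gamma_k\to\Aut(\Phi)=W(E_8)$. By \cite{Gi04,Ra04}, the split group $H_0$ of type $E_8$ has a maximal torus with this Galois action on its roots. The subalgebras attached to $R\times0$ and $0\times R$ are defined over $k$. Their root systems have Galois-stable bases, so both are isomorphic to $\g_0$, compatibly with the given identifications of Dynkin diagrams. We get an embedding $\g_0\oplus\g_0\subset\h_0$ satisfying (i). The corresponding homomorphism $\tG_0\times\tG_0\to H_0$ is trivial on the diagonal copy of $Z$. So the diagonal and the subgroup $Z\times1$ give an action of $G_0\times Z$ on $\h_0$.

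Let $\fs_0$ be the centralizer of the diagonal $\g_0$. We first study it over $\bar k$. Under the diagonal we have $V_i\otimes V_i=\mathbf 1\oplus\g_0\oplus W_i$, where the $W_i$ are self-dual, irreducible of dimension $35$ and pairwise non-isomorphic. So $\fs_0$ has dimension $3$, and $Z$ acts on it through its three nontrivial characters. Each $W_i$ has multiplicity one in $\h_0$, so $\fs_0$ acts on it by scalars. These scalars vanish because the Killing form is invariant and nondegenerate on $W_i$. Hence the centralizer of $\fs_0$ has dimension at least $28+3\cdot35=133$.

Now $\fs_0$ is reductive in $\h_0$, and the only proper Levi subalgebras of $\h_0$ of dimension $\geq133$ are those of type $E_7$, which have dimension $134$ and one-dimensional centre. So $\fs_0$ is not toral, and it is isomorphic to $\mathfrak{sl}_2$. The centralizer of a nonzero semisimple element of $\fs_0$ is a Levi subalgebra of type $E_7$. The centralizer of $\fs_0$ has codimension at most one in it, so it contains its derived algebra $\mathfrak e_7$. It follows that $\fs_0$ is the centralizer of $\mathfrak e_7$, which is the copy of $\mathfrak{sl}_2$ attached to a root.

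We now return to $k$. The group $Z$ embeds in $\Aut(\fs_0)$. It also embeds in $\mathrm{PGL}_2$: choose a separable cubic polynomial defining $L$, and let $Z$ permute its roots and $\infty$ by double transpositions. Over $\bar k$, all embeddings of $Z$ in $\mathrm{PGL}_2$ are conjugate and have self-centralizing image. So the $Z$-equivariant isomorphisms $\fs_0\to\mathfrak{sl}_2$ form a $Z$-torsor $\mathcal Z$ over $k$. The twist of $\h_0$ by the $(G_0\times Z)$-torsor $\cE\times\mathcal Z$ has the required properties.
\end{proof}

Fix such an $H$. Let $\cO\subset\h$ be the variety of root elements, and let $\mu_1,\mu_2:\h\to\g$ be the orthogonal projections onto the two copies of $\g$. They are equivariant under $\tG\times\tG$.

Choose a maximal $k$-torus $T$ of $G$, with Lie algebra $\ft$. The roots of $\h$ with respect to $\ft\oplus\ft$ are given by \eqref{eq E8 roots}. The union $\Omega$ of the $\Omega_i$ is a root system of type $D_4$, and the sets
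\[\Phi^+=\{(\omega,\omega):\omega\in\Omega\},\qquad \Phi^-=\{(\omega,-\omega):\omega\in\Omega\}\]
are the intersections of $\Phi$ with the diagonal and the antidiagonal. They are Galois-stable and define two commuting $k$-subalgebras $\h^\pm$ of type $D_4$, with Cartan subalgebras $\ft^\pm=\{(x,\pm x):x\in\ft\}$. Their root spaces lie in $\bigoplus V_i\otimes V_i$, so
\begin{equation}\label{eq pm}
\mu_1(e)\in\ft\quad\text{and}\quad\mu_2(e)=\pm\mu_1(e)\qquad\text{for } e\in\h^\pm.
\end{equation}
Let $\cO^\pm\subset\cO$ be the variety of root elements of $\h^\pm$. It is geometrically irreducible and spans $\h^\pm$. Hence the open subset $\cO^\pm_\reg$ where $\mu_1$ is regular in $\g$ is dense in $\cO^\pm$.

\begin{lemma}\label{lem moment}
\begin{enumerate}[(i)]
\item We have $\chi\circ\mu_1=\chi\circ\mu_2$ on $\cO$.
\item The closed subset of $\cO$ where $\mu_1$ or $\mu_2$ is not regular has codimension $\geq2$.
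\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $k$ is algebraically closed.

(i) Consider the action map $\tG\times\tG\times\cO^+_\reg\to\cO$. If $(g_1,g_2,e)$ maps to $e'$, then $\Ad(g_s)\ft$ is the centralizer of $\mu_s(e')$ for $s=1,2$. So the fibres have dimension at most $8$, and the image has dimension at least $56+10-8=58$. It is therefore dense. The equality holds on this image by \eqref{eq pm}.

(ii) By symmetry it is enough to treat $\mu_1$. Consider the cocharacter
\[\lambda=(4,2,1,0\,;\,2,2,1,0)\]
of the maximal torus of $H$ with Lie algebra $\ft\oplus\ft$. It is orthogonal to the seven linearly independent roots
\begin{gather*}
\varepsilon_4+\varepsilon_8,\quad \varepsilon_4-\varepsilon_8,\quad \varepsilon_3-\varepsilon_7,\quad \varepsilon_2-\varepsilon_5,\quad \varepsilon_5-\varepsilon_6,\\
\tfrac12(1,-1,1,1\,;\,-1,-1,1,-1),\quad \tfrac12(1,1,-1,1\,;\,-1,-1,-1,1).
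\end{gather*}
So it defines a maximal parabolic subgroup $P$ of $H$, whose nilradical $\mathfrak u$ is the sum of the root spaces on which $\lambda$ is positive. Choose a basis of $\Phi$ for which $\lambda$ is dominant, and let $\delta$ be the only simple root occurring in $\mathfrak u$. The root vector $e_\delta$ generates $\mathfrak u$ as a $P$-module, so the irreducible variety $P\cdot e_\delta\subset\cO$ spans $\mathfrak u$. It thus contains a point $e$ with a nonzero component in every root space of $\mathfrak u$. No root of $R$ vanishes on $(4,2,1,0)$. Hence $\mu_1(e)$ lies in the nilradical of a Borel subalgebra of $\g$ and has a nonzero component along every positive root. So $\mu_1(e)$ is a regular nilpotent element.

Suppose that the locus where $\mu_1$ is not regular has an irreducible component $\Sigma$ of codimension $1$ in $\cO$. It is stable under the connected group $\gm\times\tG\times\tG$. The flag variety $\cO/\gm\subset\mathbb P(\h)$ is projectively normal, and its Picard group is generated by the hyperplane class. So $\Sigma$ is the divisor on $\cO$ of a homogeneous polynomial $q$ of positive degree. The function $q|_\cO$ is invariant under $\tG\times\tG$, since this group has no nontrivial character. In particular it is invariant under $\lambda$. As $\lambda(s)\cdot e$ tends to $0$ with $s$, we get $q(e)=0$. Thus $e\in\Sigma$, a contradiction.
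\end{proof}

\begin{lemma}\label{lem points}
If $k$ has dimension $\leq2$, then both $\cO^+_\reg$ and $\cO^-_\reg$ have $k$-points.
\end{lemma}

\begin{proof}
Let $H^\pm$ be the adjoint group of $\h^\pm$. As $H^\pm(k)$ is dense in $H^\pm$, it suffices to find a $k$-point on $\cO^\pm$.

The algebra $\fs$ lies in the centralizer $\ft^+\oplus\h^-$ of $\ft^+$. Being perfect, it lies in $\h^-$. By Lemma \ref{lem E8} it contains a root element of $\h$ defined over $k$. By the characterization recalled above, this is also a root element of $\h^-$. So $\cO^-(k)\neq\emptyset$. A root element has rank $2$ in each $8$-dimensional representation, so the Allen algebra of $H^-$ has index at most $2$ over each factor of its centre. By Theorem \ref{thm known} (a) and (b), all torsors under the simply connected cover of $H^-$ are trivial.

All subsystems of type $D_4\times D_4$ in $\Phi$ are conjugate. So over $\bar k$ we have
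\[\h=\h^+\oplus\h^-\oplus\bigoplus_{j=1}^3V_j^+\otimes V_j^-,\]
where the $V_j^\pm$ are the three $8$-dimensional irreducible representations of $\h^\pm$. The Galois group permutes the last three summands, and this identifies the cubic algebras of $H^+$ and $H^-$. Each of these summands is a representation defined over the fixed field of its stabilizer, so its Tits algebra is trivial. This says that the tensor product of the two Allen algebras is split. They have period at most $2$, so they are isomorphic. Lemma \ref{lem Tits class} now gives $H^+\cong H^-$, whence $\cO^+(k)\neq\emptyset$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm psi3}]
Choose $e^\pm\in\cO^\pm_\reg(k)$. Let $e_0\in\cO(k)$, and let $N$ be the unipotent radical of a parabolic $k$-subgroup of $H$ opposite to the stabilizer of the line $ke_0$. Then $N\cong\A^{57}_k$, and
\[\gm\times N\to\cO,\qquad(s,n)\mapsto s\Ad(n)e_0,\]
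is an open immersion. After conjugating $e_0$ and $N$ by a general element of $H(k)$, we may assume that its image contains $e^+$ and $e^-$. After rescaling these two points, we may assume that they lie in the affine space $N\cdot e_0$.

Let $U\subset N\cdot e_0$ be the open subset where $\mu_1$ and $\mu_2$ are regular. This condition is invariant under $\gm$, so the complement of $U$ has codimension $\geq2$ by Lemma \ref{lem moment} (ii). By Lemma \ref{lem moment} (i), the sections $\mu_1,\mu_2\in\g(U)$ have the same image $c\in\fc(U)$. So $a(\mu_1)$ and $a(\mu_2)$ lie in the same abelian group $H^1(U,J_c)$, and we can form
\[\eta=[\,2a(\mu_1)+a(\mu_2)\,]\in H^1(U,G_0).\]
Put $x^\pm=\mu_1(e^\pm)$. These are regular semisimple elements of $\g(k)$. By \eqref{eq pm} and Lemma \ref{lem D4 tori} (i),
\[\eta(e^+)=[3a(x^+)]=\psi^3\xi,\qquad \eta(e^-)=[2a(x^-)+a(-x^-)]=[a(x^-)]=\xi.\]
These two fibres are equal by Lemma \ref{lem constant} (i).
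\end{proof}

\section{Serre's Conjecture II}\label{sec Serre}

In this section the characteristic of $k$ is arbitrary.

\begin{theorem}\label{thm main}
Let $k$ be a field of dimension $\leq2$ and let $\tG$ be a simply connected $k$-group of type $D_4$. Then $H^1(k,\tG)=1$.
\end{theorem}

\begin{proof}
Assume first that $k$ has characteristic $0$. By Theorem \ref{thm known} (a), we may assume that $L$ is a field. Write the adjoint group as $G=G_\cE$, where $\cE$ is a torsor under its quasi-split inner form $G_0$. Let $X$ be a $\tG$-torsor, and let $\xi$ and $\xi'$ be the classes of $\cE$ and $X\times^{\tG}\cE$. The field $L$ has dimension $\leq2$ and $\tG_L$ is not trialitarian, so $X(L)\neq\emptyset$ by Theorem \ref{thm known} (a). Theorems \ref{thm descent} and \ref{thm psi3} give
\[\xi=\psi^3\xi=\psi^3\xi'=\xi'.\]
This means that the image of $X$ in $H^1(k,G)$ is trivial. So $X$ comes from $H^1(k,Z)$, and it is trivial by Theorem \ref{thm known} (c).

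By Shapiro's Lemma, the conjecture follows in characteristic $0$ for all simply connected groups whose absolute factors have type $D_4$. Izquierdo and Lucchini Arteche have shown that if the conjecture holds for the groups of a given type over countable fields of characteristic $0$, then it holds for the groups of that type over all fields of dimension $\leq2$ \cite[\S 4.3]{ILA}. This gives the case of positive characteristic.
\end{proof}

\begin{corollary}\label{cor ABCD}
Let $k$ be a field of dimension $\leq2$ and let $G$ be a semisimple simply connected $k$-group with no factor of type $E_6$, $E_7$ or $E_8$. Then $H^1(k,G)=1$.
\end{corollary}

\begin{proof}
Shapiro's Lemma reduces us to absolutely almost simple groups. Type $D_4$ is Theorem \ref{thm main}, and the other types are covered by \cite{BP,BFT,ILA}.
\end{proof}

\begin{corollary}\label{cor classification}
Let $k$ be a field of dimension $\leq2$. Two adjoint $k$-groups of type $D_4$ are isomorphic if and only if their pairs $(L,A)$ are isomorphic over $k$.
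\end{corollary}

\begin{proof}
Lemma \ref{lem Tits class} holds in every characteristic, with the same proof in flat cohomology. It remains to apply Theorem \ref{thm main}.
\end{proof}

\section{Torsors of type $E_8$ and solvable extensions}\label{sec E8}

For a split group and a cyclic extension, the cocycle of \S\ref{sec descent} can be deformed over an affine space, and no local analysis is needed.

\begin{theorem}\label{thm E8}
Let $k$ be a field of characteristic $0$ and let $G_0$ be the split $k$-group of type $E_8$. A $G_0$-torsor $\cE$ that is split by a solvable Galois extension $k'/k$ of degree prime to $30$ is trivial.
\end{theorem}

\begin{proof}
By induction we may assume that $k'/k$ is cyclic of degree $n$, with generator $\sigma$. Choose an integer $m$ with $mn\equiv1\pmod{60}$.

We use the group version of \S\ref{sec Kostant}, due to Steinberg \cite{St65}. The quotient $\chi:G_0\to G_0/\!/G_0$ is smooth on the set of regular elements, whose complement has codimension $3$. The regular elements in each geometric fibre form one conjugacy class, and $\chi$ has a section with regular values. Let $J$ now denote the centralizer of this section. As in \S\ref{sec Adams}, it is smooth and commutative, and a regular element $\gamma$ of $G_\cE$ has a class $a(\gamma)$ in the cohomology of $J_{\chi(\gamma)}$ such that $[a(\gamma)]$ is the class of $\cE$.

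Let $N^\pm$ be the unipotent radicals of two opposite Borel subgroups, and let
\[u_r:(N^+\times N^-)^r\to G_0\]
be the product map. For large $r$ it is dominant, hence generically smooth. The map $u_{r+r'}$ is smooth at $(w,w')$ as soon as $u_r$ is smooth at $w$ or $u_{r'}$ is smooth at $w'$. So for all large $r$, the map $u_r$ is smooth outside a subset of codimension $\geq2$.

Choose $p\in\cE(k')$. Choose also $h_0\in G_0(k)$ and $h_1\in G_\cE(k)$ whose $n$-th powers are regular semisimple. Put $g_0=h_0$ and $g_1=p^{-1}h_1\sigma(p)$. As $G_0(k')$ is generated by $N^\pm(k')$, we can take $r$ as above and so large that $g_0$ and $g_1$ are images of $k'$-points under $u_r$. Consider the affine space $S=R_{k'/k}\bigl((N^+\times N^-)^r\bigr)$. The map $u_r$ gives an element $g\in G_0(S_{k'})$, which takes the values $g_0$ and $g_1$ at two points $s_0,s_1\in S(k)$. Set
\[\gamma=g\,\sigma(g)\cdots\sigma^{n-1}(g).\]
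Since $\sigma(\gamma)=g^{-1}\gamma g$, both $c=\chi(\gamma)$ and the open subset $U\subset S$ where $\gamma$ is regular are defined over $k$. Over $k'$ the map $\gamma$ is $u_{rn}$, so the complement of $U$ has codimension $\geq2$. By Lemma \ref{lem constant} (i), the torsor
\[[\,m\Cores_{k'/k}a(\gamma)\,]\in H^1(U,G_0)\]
has isomorphic fibres at $s_0$ and $s_1$. We have $\gamma(s_0)=h_0^n$ and $\gamma(s_1)=p^{-1}h_1^np$, so these fibres are $[mn\,a(h_0^n)]$ and $[mn\,a(h_1^n)]$.

Finally, every cocharacter $\lambda$ of a maximal torus satisfies $\sum_{\delta\in\Phi}\langle\delta,\lambda\rangle\delta^\vee=60\lambda$. As in Lemma \ref{lem D4 tori} (ii), the first cohomology group of such a torus is therefore killed by $60$. So the two fibres are $[a(h_0^n)]=1$ and $[a(h_1^n)]$, which is the class of $\cE$.
\end{proof}

\end{document}
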